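\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\vol}{\mathrm{vol}}
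\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Selmer groups and $4$-ranks along products of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E/\Q$ have full rational $2$-torsion and no cyclic $4$-isogeny. We find the distribution and the moments of the $2$-Selmer groups of the twists of $E$ by a product of arbitrarily many linear forms in two or more variables. For generic such products, a positive proportion of the twists have rank $0$, and the $4$-ranks of the associated quadratic fields follow Gerth's law.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix $n\geq 2$ and $k\geq 3$. Let $L_1,\dots,L_k\in\Z[t_1,\dots,t_n]$ be primitive, pairwise non-proportional linear forms spanning a space of dimension $n$, and put $P=cL_1\cdots L_k$ with $c$ a non-zero integer. Let $E$ be the curve $y^2=(x-r_1)(x-r_2)(x-r_3)$, where the $r_i$ are distinct integers. We study the fibres
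\[
E(\bt):\quad P(\bt)y^2=(x-r_1)(x-r_2)(x-r_3).
\]
The parameter runs over the set $\cB(B)$ of $\bt\in\Z^n$ in a fixed residue class, to any fixed modulus, with $\max_i|t_i|\leq B$ and $P(\bt)\neq0$. For $k>n$ the values of $P$ form a thin sequence.

For each $j$ choose a primitive $\mathbf v_j\in\Z^n$ with $L_j(\mathbf v_j)=0$ and $\Delta_{ij}:=L_i(\mathbf v_j)\neq0$ for $i\neq j$. Set
\[
\Omega:=2c\prod_{a<b}(r_a-r_b)\prod_{i\neq j}\Delta_{ij}.
\]
An element of $\Sel^2(E(\bt))$ is a pair of rational square classes. We call it \emph{algebraic} if both are products of factors taken from $-1$, the primes dividing $\Omega$, and $L_1(\bt),\dots,L_k(\bt)$. The algebraic elements form a subgroup of bounded order containing the image of the $2$-torsion. Let $s(\bt)$ be its codimension. Up to a factor $2$, the Poonen--Rains probabilities \cite{PR} are
\[
\alpha_j:=\prod_{i\geq1}(1+2^{-i})^{-1}\prod_{i=1}^j\frac{2}{2^i-1},\qquad \alpha_0=0.419\ldots,\quad \alpha_1=0.838\ldots.
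\]

\begin{theorem}\label{tSelmer}
Assume that $E$ has no rational cyclic subgroup of order $4$. Then for all integers $j,m\geq0$ we have, as $B\to\infty$,
\begin{gather*}
\#\{\bt\in\cB(B):s(\bt)=j\}=\alpha_j\,\#\{\bt\in\cB(B):s(\bt)\equiv j\bmod 2\}+o(B^n),\\
\sum_{\bt\in\cB(B)}2^{ms(\bt)}\sim\#\cB(B)\prod_{i=1}^m(1+2^i).
\end{gather*}
\end{theorem}

We say that $P$ is \emph{generic} in either of two cases. The first is that $n\geq3$ and any three of the $L_i$ are linearly independent. The second is that $n=2$ and each $\Delta_{i,i+1}=\pm\Delta_{i+1,i}$, for $i<k$, is divisible to an odd power by a prime dividing none of the other factors of $\Omega$. Generic binary forms of every degree exist by the Chinese remainder theorem.

\begin{corollary}\label{cRank}
Keep the assumption of Theorem~\ref{tSelmer}. Suppose that $P$ is generic, or that two of the three differences $r_a-r_b$ are each divisible to an odd power by a prime not dividing $c\prod\Delta_{ij}$. Order all $\bt\in\Z^n$ by height. Then $\Sel^2(E(\bt))$ has average size $12$, and the upper limit of the average rank is less than $1.33$. Both root numbers occur with positive density. At least $41.9\%$ of the fibres with root number $+1$ have rank $0$, and at least $83.8\%$ of those with root number $-1$ have rank at most $1$.
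\end{corollary}

For class groups, omit the factors $r_a-r_b$ from $\Omega$. Put $\eta_j:=\prod_{1\leq i\leq j}(1-2^{-i})$ and
\[
\gamma_{j,u}:=2^{-j(j+u)}\frac{\eta_\infty}{\eta_j\eta_{j+u}}.
\]

\begin{theorem}\label{tClass}
Let $P$ be generic and $j\geq0$. Among the $\bt\in\cB(B)$ with $P(\bt)<0$, the proportion for which the narrow class group of $\Q(\sqrt{P(\bt)})$ has $4$-rank $j$ tends to $\gamma_{j,0}$. Among those with $P(\bt)>0$ it tends to $\gamma_{j,1}$.
\end{theorem}

Theorem~\ref{tMain} contains a version for non-generic $P$. Since congruence conditions are allowed, all these results also hold for primitive $\bt$. The case $n=2$ therefore covers the elliptic surfaces $P(t)y^2=(x-r_1)(x-r_2)(x-r_3)$, with $t\in\Q$ ordered by height, for every $P\in\Q[t]$ of degree at least $3$ whose roots are simple and rational. For example, Corollary~\ref{cRank} applies to the K3 surface $(t^3-t)y^2=x(x-3)(x+5)$.

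\subsection{New ingredients}
The Selmer group is the kernel of a matrix of Legendre symbols between the primes dividing $P(\bt)$. Call a prime large if it exceeds $B^\epsilon$. A sieve controls the symbols between the other primes, and Koymans--Pagano--Sofos \cite{KPS} showed that this suffices for upper bounds. It does not suffice for a distribution, because a single entry can alter the kernel.

We never estimate the symbols between two large primes. Instead we consider many fibres $g\bw$ at once, where $g$ runs over a fixed finite set of integer matrices. The large primes dividing $L_i(g\bw)$ depend only on $\bw$ and on the form $L_i\circ g$ up to scalars. Suppose that there are far fewer pairs $\{L_i\circ g,L_j\circ g\}$ than matrices. Then the unknown symbols carry far fewer bits than there are fibres. We show that, for each possible value of these bits, the Selmer ranks of the fibres are independent and have the predicted law. A large deviation bound then handles all values simultaneously. This comparison of entropy with concentration is reminiscent of Tao's work \cite{Tao}.

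The case $n=2$ is the hardest, since a typical set of matrices then has about as many pairs as elements. We obtain many coincidences by using matrices whose determinant is divisible by half of the primes in a long interval.

The independence comes from the symbols between a large prime and a smaller one. For these we need Gowers uniformity, with any logarithmic saving, along progressions whose modulus is a power of $B$. Applying Cauchy--Schwarz to the average over the smaller prime turns this into a Type I estimate for nilsequences. That estimate is accessible through the work of Leng \cite{Leng} and Leng--Sah--Sawhney \cite{LSS}. It is essential that the permitted size of the modulus does not depend on the order of the Gowers norm.

\subsection{Previous results on ranks}
For $P(t)=t$ the $2$-Selmer distribution is due to Heath-Brown \cite{HB}, Swinnerton-Dyer \cite{SD} and Kane \cite{Kane}, and Smith \cite{Smith} treated the higher Selmer groups. For an arbitrary polynomial, the Selmer moments are bounded by \cite{KPS}. That paper singles out the mutual symbols between divisors of polynomial values as being beyond existing methods. Koymans--Smith \cite{KS} found the order of magnitude of the $\ell$-Selmer moments in all families with constant $\ell$-torsion, again leaving the large primes uncontrolled. Bortolussi \cite{Bor} obtained the first moment for twists of the congruent number curve by almost all polynomials, with $t$ very small compared with the coefficients. We know of no earlier determination of the distribution for a fixed binary form of degree at least $3$.

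Fibres of prescribed rank have been constructed by making the factors of the discriminant prime. This was done under Schinzel's hypothesis in \cite{CTSSD}, and through additive combinatorics in \cite{KP,Zywina}. Such fibres have density zero. Silverman \cite{Silverman} conjectured that the rank of almost every fibre exceeds the generic rank by at most one. Corollary~\ref{cRank} gives this for an explicit positive proportion of the fibres, independent of the degree. Our method does not give density one, and it does not apply when $P$ has an irreducible factor of degree greater than $1$.

\subsection{Previous results on class groups}
Gerth \cite{Gerth} found the probabilities $\gamma_{j,u}$, and Fouvry--Kl\"uners \cite{FK} established them for all quadratic fields ordered by discriminant. Upper bounds for $2$-power torsion along polynomial values are proved in \cite{KS}.

\subsection{Structure of the paper}
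In \S\ref{sMatrices} both problems are expressed through one alternating matrix. We treat its small primes in \S\ref{sSieve} and the symbols with one large prime in \S\ref{sOsc}. The sets of matrices are constructed and used in \S\ref{sConst}. The main theorems follow in \S\ref{sFinal}.

\subsection*{Notation}
\begin{itemize}
\item $V=\F_2e_1\oplus\F_2e_2$ carries its symplectic form $\langle\,,\rangle$. The same brackets denote the sum of these forms on a power of $V$. The group $V\otimes\Q^\ast$ is written additively.
\item $[a/p]\in\F_2$ is the additive Legendre symbol of a square class of even valuation at $p$. It extends linearly to unramified elements of $V\otimes\Q^\ast$, with values in $V$.
\item $h:=\log\log B$. A prime is \emph{medium} if it lies between $\exp((\log B)^{1/100})$ and $\exp((\log B)^{99/100})$. Given $\epsilon>0$, it is \emph{large} if it exceeds $B^\epsilon$ and \emph{small} otherwise. Thus medium primes are small.
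\item $|\cdot|$ is the maximum norm on vectors and matrices. The symbol $o(1)$ refers to $B\to\infty$ with all other parameters fixed. Implied constants may depend on $P$ and $E$.
\end{itemize}

\section{Selmer matrices}\label{sMatrices}
\subsection{Two Selmer structures}\label{ssStructures}
Let $d=P(\bt)$ and $H_v:=V\otimes\Q_v^\ast$. The local Tate pairing on $H_v$ is the tensor product of $\langle\,,\rangle$ with the Hilbert symbol. In both problems there are quadratic forms $q_v$ on $H_v$, independent of $d$, which polarize to this pairing and sum to zero on global classes. There are also Lagrangian subspaces $W_v\subseteq H_v$, depending only on the square class of $d$ in $\Q_v$, and a linear map $\delta:V\to V\otimes\Z[1/\Omega]^\ast$. For $p\nmid\Omega$, the space $W_p$ is the unramified subgroup if $v_p(d)$ is even, and otherwise
\begin{equation}\label{eLocal}
W_p=\{a\otimes d+\delta(a):a\in V\}.
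\end{equation}
Let $\Sel$ be the group of $x\in V\otimes\Q^\ast$ lying in every $W_v$, and let $\Alg$ be its subgroup of algebraic elements. For $p\nmid\Omega$ define $T_p\in\mathrm{End}(V)$ by $T_pa=[\delta(a)/p]$. Let $\mathcal T$ be the unital algebra generated by the $T_p$.

\subsubsection*{Elliptic case}
Here $V=E[2]$, the $W_v$ are the Kummer images for $E(\bt)$, and $\delta$ is the Kummer map of $E$ on its $2$-torsion. See \cite[\S4]{PR} and \cite[\S5]{KMR} for the forms $q_v$ and their invariance under twisting. Frobenius at $p$ acts on $E[4]$ as $1+2T_p$. Hence $\mathrm{tr}\,T_p=[-1/p]$, and our assumption on $E$ says that $\mathcal T$ acts irreducibly. The element of $\mathcal T$ attached to complex conjugation has trace $1$. It is singular because $E(\mathbb R)$ has a point of order $4$. So $\mathcal T$ is not a field, and therefore $\mathcal T=\mathrm{End}(V)$.

\subsubsection*{Class group case}
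Here $q_v(e_1\otimes x+e_2\otimes y)$ is the Hilbert symbol $(x,y)_v$, and $W_v=e_1\otimes W_v^1+e_2\otimes(W_v^1)^\perp$. The group $W_v^1$ has order $2$. It is generated by $d$ at the finite places ramified in $\Q(\sqrt d)$, by the non-trivial unramified class at the other finite places, and by $-1$ at infinity. Thus $\delta(e_1)=0$ and $\delta(e_2)=e_2\otimes(-1)$. Again $\mathrm{tr}\,T_p=[-1/p]$, and now $\mathcal T$ is the diagonal algebra. We have $\Sel=\Sel_1\oplus\Sel_2$. For non-square $d$, R\'edei's theorem \cite{Stevenhagen} and global duality give
\begin{equation}\label{eRedei}
\dim\Sel_1=\dim\Sel_2=1+\mathrm{rk}_4\,\mathrm{Cl}^+(\Q(\sqrt d)).
\end{equation}
In this case the spaces in the rest of this section split into an $e_1$-part and an $e_2$-part, and we choose all complements compatibly.

\smallskip
Write $\Alt(\cY)$ for the alternating forms on a space $\cY$. In the class group case we require them to vanish on each of the two parts. A tensor $\xi=a_1\otimes a_1'+a_2\otimes a_2'\in V\otimes V$ is \emph{admissible} if it is non-zero and, in the class group case, lies in the span of $e_1\otimes e_2$ and $e_2\otimes e_1$. Put $a=(a_1,a_2)$ and $a'=(a_1',a_2')$. The description of $\mathcal T$ shows that
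\begin{equation}\label{eAdm}
\xi\text{ admissible}\quad\Longrightarrow\quad\langle Ta,a'\rangle\neq0\text{ for some }T\in\mathcal T.
\end{equation}

\subsection{The alternating form}
Let $\Sigma$ be a finite set of places containing $\infty$ and the primes dividing $\Omega$. Suppose that $d$ is \emph{$\Sigma$-square-free}, meaning that $p^2\nmid d$ for $p\notin\Sigma$. Let $S$ be the set of primes outside $\Sigma$ dividing $d$. Let $\cX$ be the tensor product of $V$ with the $(\Sigma\cup S)$-units, and define $\cX_\Sigma$ likewise from the $\Sigma$-units. Write $x=x_\Sigma+\sum_{p\in S}x_p\otimes p$ and $d=d_\Sigma\prod_{p\in S}p$. By \eqref{eLocal}, the condition at $p\in S$ is the vanishing of
\begin{equation}\label{eRow}
\rho_p(x):=\Big[\frac{x+x_p\otimes d}{p}\Big]+T_px_p=\sum_{q\in S,\,q\neq p}[q/p](x_q+x_p)+[x_\Sigma/p]+[d_\Sigma/p]x_p+T_px_p.
\end{equation}
The next construction goes back to \cite{CTSSD,SD}.

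\begin{lemma}\label{lForm}
There is a form $M\in\Alt(\cX)$ of the shape
\begin{equation}\label{eForm}
M(x,y)=M_\Sigma(x,y)+\sum_{p\in S}\langle x_p,\rho_p(y)\rangle
\end{equation}
whose radical is the direct sum of $\Sel$ and a subspace of $\cX_\Sigma$. Here $M_\Sigma$ is a bilinear form on $\bigoplus_{v\in\Sigma}H_v$ depending only on the square classes of $d$ at $\Sigma$.
\end{lemma}

\begin{proof}
By global duality $\cX$ is a Lagrangian in $\bigoplus_{v\in\Sigma\cup S}H_v$. Choose Lagrangian complements $W_v'$ to the $W_v$, taking the unramified subgroup for $v\in S$. Let $W$ and $W'$ be the direct sums, and let $M(x,y)$ be the Tate pairing of the components $x_W$ and $y_{W'}$. This has the shape \eqref{eForm}, and $M(x,x)=\sum_vq_v(x)=0$. An element $y$ is in the radical exactly when $y_{W'}\in\cX^\perp=\cX$. The radical is therefore $(\cX\cap W)\oplus(\cX\cap W')$.
\end{proof}

\subsection{Separating the large primes}\label{ssSchur}
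Suppose that each $L_i(\bt)$ has a large prime factor. For a large $p\mid L_i(\bt)$, let $p^+$ be the largest prime factor of $L_i(\bt)$. Then $\cX=\cX_0\oplus\cX_1$, where
\[
\cX_0:=\{x:x_p=x_{p^+}\text{ for all large }p\in S\},\qquad \cX_1:=\bigoplus_{p\in S\text{ large},\ p\neq p^+}V\otimes p.
\]
Let $A$ be the restriction of $M$ to $\cX_0$, and let $N$ be its radical. Let $b:\cX_1\to\cX_0^\ast$ be the map induced by $M$. Choose a complement $N'$ to $N$ in $\cX_0$. For $f\in\cX_0^\ast$ let $x_f\in N'$ satisfy $A(x_f,\cdot)=f$ on $N'$, and put $A^\ast(f,f'):=f'(x_f)$. Define
\[
C(y,y'):=M(y,y')+A^\ast(by,by'),\qquad\cY:=\{y\in\cX_1:by\text{ vanishes on }N\}.
\]
Then $C\in\Alt(\cX_1)$, and
\begin{equation}\label{eSchur}
\Sel/(\Sel\cap\cX_0)\cong\mathrm{rad}(C|_\cY).
\end{equation}
Indeed, $x+y$ is orthogonal to $\cX_0$ exactly when $y\in\cY$ and $x\in x_{by}+N$. Some such $x$ makes $x+y$ orthogonal to $\cX_1$ exactly when $C(y,\cdot)$ vanishes on $\cY$. Now apply Lemma~\ref{lForm}, noting that $\cX_\Sigma\subseteq\cX_0$.

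Let $R_i$ be the set of medium primes dividing $L_i(\bt)$. Let $\mathbb B_i$ be the space of $\beta\in\F_2^{R_i}$ with $\sum_q\beta_q=0$. For $a\in V$ write $\beta\otimes a$ for the functional $x\mapsto\sum_q\beta_q\langle x_q,a\rangle$ on $\cX_0$.

Take a large prime $p\neq p^+$ and $\beta\in\mathbb B_i$. Formally add $\beta_q$ to each of $[p/q]$, $[q/p]$, $[p^+/q]$ and $[q/p^+]$, for all $q\in R_i$. We call this operation a \emph{flip}. By \eqref{eRow} it changes $M(x,y)$ by
\[
\sum_{q\in R_i}\beta_q\big(\langle x_q,y_p+y_{p^+}\rangle+\langle x_p+x_{p^+},y_q\rangle\big).
\]
So a flip preserves $A$ and $M|_{\cX_1}$, and its only effect is
\begin{equation}\label{eFlip}
b(a\otimes p)\longmapsto b(a\otimes p)+\beta\otimes a\qquad(a\in V).
\end{equation}
For $\xi=\sum_sa_s\otimes a_s'$ we put $A^\ast_\xi(\beta,\beta'):=\sum_sA^\ast(\beta\otimes a_s,\beta'\otimes a_s')$.

\begin{definition}\label{dGood}
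Given $\Sigma,\epsilon,K_0,K_1$ and $B$, the point $\bt$ is \emph{good} if
\begin{itemize}
\item $P(\bt)$ is $\Sigma$-square-free and each $L_i(\bt)$ has a large prime factor;
\item $\dim N\leq K_0$ and $\dim\cX_1\geq K_0+K_1$;
\item $A^\ast_\xi$ has rank at least $\sqrt h$ on $\mathbb B_i\times\mathbb B_j$, for all $i\neq j$, all admissible $\xi$ and all choices of $N'$.
\end{itemize}
\end{definition}

These conditions are unaffected by flips.

\section{Sieving}\label{sSieve}
In this section we prove the following result, using only the small primes.

\begin{theorem}\label{tGood}
For every $\kappa>0$ there are $\Sigma$ and $K_0$ with the following property. Let $K_1$ be arbitrary, let $\epsilon$ be small enough, and let $B$ be large in terms of $\epsilon$. Then all but $\kappa B^n$ of the points $|\bt|\leq B$ are good and satisfy $\Sel\cap\cX_0=\Alg$. For these points, every element $x_0+\sum_ia_i\otimes L_i(\bt)$ of $\Sel$ with $x_0\in\cX_\Sigma$ satisfies
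\begin{equation}\label{eAlg}
x_0=\sum_{i\neq j}(a_i+a_j)\otimes\Delta_{ij}+a_j\otimes c+\delta(a_j)\qquad(1\leq j\leq k).
\end{equation}
If any three of the $L_i$ are linearly independent, then moreover $a_1=\dots=a_k$.
\end{theorem}

\subsection{A model for the small primes}
Let $S_0$ be the set of small primes in $S$, and let $R=\bigcup_iR_i$. For $q\in S_0$ put $\lambda_q:=[(d/q)/q]$. The \emph{type} of $q\in R_j$ consists of the character $[\,\cdot/q]$ on the $\Sigma$-units together with the vector $([L_i(\bt)/q])_{i\neq j}$. The primes in each $R_j$ are labelled in a random order.

We take $\bt$ uniformly in $|\bt|\leq B$, subject to $p^2\nmid P(\bt)$ for all small $p\notin\Sigma$. An error is \emph{negligible} if its upper limit as $B\to\infty$ tends to $0$ with $\epsilon$.

\begin{lemma}\label{lModel}
The following hold up to a negligible error in total variation.
\begin{enumerate}
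\item[(i)] We have $|R_j|\geq0.97h$ for all $j$, and $|S_0\setminus R|\leq0.03kh$.
\item[(ii)] Given the $|R_j|$, the types are independent. The character of $q\in R_j$ is uniform. Given the character, the vector is uniform on $([\Delta_{ij}/q])_{i\neq j}+Z_j$ for a fixed subspace $Z_j\subseteq\F_2^{k-1}$. If any three of the $L_i$ are independent, then $Z_j=\F_2^{k-1}$.
\item[(iii)] Condition on the $|R_j|$, the types, the primes $p\in S_0\setminus R$, and $\bt\bmod p^2$ for these $p$. Take the bits $\lambda_q$ for $q\in R$, and one bit $[p/q]$ for each pair $\{p,q\}\subseteq S_0$ meeting $R$. Then these bits are independent and uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
Record $\bt\bmod p^2$ for every $p\in S_0$, and compare with the model in which the classes $\bt\bmod p^2$ are independent. In both settings Markov's inequality gives $\prod_{p\in S_0}p\leq B^{\sqrt\epsilon}$, except with probability $O(\sqrt\epsilon)$. Each record with this property has the same probability in both settings up to a negligible relative error, by the fundamental lemma \cite[Lemma 6.3]{IK}. So we may work in the independent model.

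There $\lambda_q$ is uniform given $\bt\bmod q$. With a further error $o(1)$, the $R_j$ are independent Poisson processes of intensity $1/q$ on the medium primes. Part (i) follows from Mertens' theorem and Chebyshev's inequality.

Restrict a product of some of the $L_i$, $i\neq j$, to the hyperplane $L_j=0$. If the result is a constant times a square, its symbol at $\bt$ equals its symbol at $\mathbf v_j$. Otherwise its quadratic character has mean $O(q^{-1/2})$ by Weil's bound. This gives the law of the vector in (ii), for each given $q$, with error $O(q^{-1/2})$.

Now reveal the medium primes one at a time. Let $D$ run over the square-free products of $-1$, primes of $\Sigma$, primes of $S_0\setminus R$ and primes already revealed. The character $D\mapsto[D/q]$ of the next prime is within $\sum_{D\neq1}\Theta(D)$ of uniform, where
\[
\Theta(D):=\Big|\sum_{q\text{ medium}}\frac1q\Big(\frac Dq\Big)\Big|.
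\]
A given $D$ occurs with probability $O_\Sigma(k^{\omega(D)}/|D|)$. We may assume that $|D|\leq B$ and that there are at most $\log B$ steps. It remains to note that
\[
\sum_{D\neq1,\ 0<|D|\leq B}\frac{\mu^2(|D|)k^{\omega(D)}}{|D|}\Theta(D)\ll(\log B)^{-2}.
\]
For $|D|>(\log B)^{A_0}$, with $A_0$ a large constant, this follows on dyadic ranges from the bilinear bound for Jacobi symbols \cite[Lemma 4.3]{KPS}. That bound saves a power of the shorter range and loses a fixed power of $\log B$. The remaining $D$ are covered by the Siegel--Walfisz theorem.
\end{proof}

\subsection{Moments of the small matrix}
Let $m=|S_0|$ and identify $V^{S_0}$ with $\bigoplus_{p\in S_0}V\otimes p$. On this space the maps $\rho_q$, for $q\in S_0$, form the operator
\[
(\cA x)_q=\sum_{p\in S_0,\ p\neq q}[p/q]x_p+(\lambda_q+T_q)x_q.
\]
We average over the bits in Lemma~\ref{lModel}(iii). The resulting constraints are a form of Heath-Brown's unlinked indices \cite{HB}.

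Let $e\in\{1,2\}$. Give $U:=V^e\times V^e$ the quadratic form $(X,Y)\mapsto\langle X,Y\rangle$, with polar form $\{\,,\}$. For $\mathbf u=(u_p)_p=(X_p,Y_p)_p\in U^{S_0}$ put $F(\mathbf u):=\langle\cA X,Y\rangle$.

\begin{lemma}\label{lMoment}
For any set $\mathcal U\subseteq U^{S_0}$ we have
\[
4^{-em}\,\E\sum_{\mathbf u\in\mathcal U}(-1)^{F(\mathbf u)}=4^{-em}\sum_H\sum_{\mathbf u\in\mathcal U\cap H^{S_0}}(-1)^{F(\mathbf u)}+O(2^{-h}),
\]
where $H$ runs over the Lagrangians of $U$. If $T_pH\not\subseteq H$ for $r$ primes $p\in S_0$, then the sum over the whole of $H^{S_0}$ is $O(4^{em}2^{-r/2})$.
\end{lemma}

\begin{proof}
Write $\iota_p=[-1/p]$, so that $[p/q]+[q/p]=\iota_p\iota_q$. The coefficient of the bit $[p/q]$ in $F$ is $\{u_p,u_q\}$, and that of $\lambda_q$ is $\langle X_q,Y_q\rangle$. So $\mathbf u$ contributes only if the $u_q$ with $q\in R$ span a totally singular space $H$ and every $u_p$ lies in $H^\perp$. A Lagrangian has $4^e$ elements and equals its own orthogonal. Smaller spans contribute $O(2^{-|R|}4^{e(m-|R|)})=O(2^{-h})$ to either side, by Lemma~\ref{lModel}(i). This proves the first claim.

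On $H^{S_0}$ we have
\[
F=\sum_{p<q}\iota_p\iota_q\langle X_q,Y_p\rangle+\sum_p\langle T_pX_p,Y_p\rangle.
\]
Use $\langle T_px,y\rangle+\langle x,T_py\rangle=\iota_p\langle x,y\rangle$ and the symmetry of $\langle X,Y'\rangle$ on $H$. The polar form of $F$ then becomes
\[
\Big\langle\sum_p\iota_pX_p,\sum_p\iota_pY_p'\Big\rangle+\sum_p\{T_pu_p,u_p'\}.
\]
The first term has rank at most $4$. The $p$-th summand of the second is non-zero whenever $T_pH\not\subseteq H$. So the rank is at least $r-4$, and the second claim is the usual bound for Gauss sums.
\end{proof}

\subsection{Proof of Theorem \ref{tGood}}
Choose $\Sigma$ so large that $P(\bt)$ is $\Sigma$-square-free for all but $\kappa B^n/4$ points.

\subsubsection*{The radical}
Lemma~\ref{lMoment} with $e=1$ gives $\E|\ker\cA|=O(1)$. The elements of $N$ that lie in $V^{S_0}$ and are locally trivial at $\Sigma$ have codimension $O(|\Sigma|)$ in $N$. They lie in $\ker\cA$ by \eqref{eForm}. Hence we can choose $K_0$, independently of small $\epsilon$, so that $\dim N\leq K_0$ for all but $\kappa B^n/4$ further points.

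\subsubsection*{The rank condition}
Fix $i\neq j$ and an admissible $\xi$, with $a,a'\in V^2$ as in \eqref{eAdm}. Let $\mathcal Z$ be the space of $X\in(V^2)^{S_0}$ such that
\[
\langle X_q,a'\rangle=0\ \ (q\in R_j),\qquad(\cA X)_q\in\F_2a\ \ (q\in R_i),\qquad(\cA X)_q=0\ \ (q\notin R_i).
\]
Then $2^{-|R_i|}\E|\mathcal Z|$ is the quantity in Lemma~\ref{lMoment} with $e=2$, where $\mathcal U$ is defined by $\langle X_q,a'\rangle=0$ on $R_j$ and $\langle a,Y_q\rangle=0$ on $R_i$.

If $H$ is not contained in both of these hyperplanes, it contributes $O(2^{-0.97h})$. Otherwise $H^{S_0}\subseteq\mathcal U$, and $H=H^\perp$ contains $(a,0)$ and $(0,a')$. By \eqref{eAdm} it is then not stable under $\mathcal T$. By Lemma~\ref{lModel}(ii) we may assume that each possible value of $T_q$ is taken by $\gg h$ primes. Lemma~\ref{lMoment} and Markov's inequality now give a constant $c_1>0$ such that, with negligible exceptions,
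\[
\dim\mathcal Z\leq|R_i|-c_1h.
\]

Suppose that $A^\ast_\xi$ has rank $r$ on $\mathbb B_i\times\mathbb B_j$. Consider the $\beta$ in its left kernel for which both $\beta\otimes a_s$ vanish on $N$. They form a space of dimension at least $|R_i|-1-r-2K_0$. On it the linear map $\beta\mapsto X:=(x_{\beta\otimes a_s})_s$ is injective, we have $A(x_{\beta\otimes a_s},\cdot)=\beta\otimes a_s$, and $\langle X_q,a'\rangle$ is constant for $q\in R_j$. On a subspace of codimension $O(|\Sigma|)$ this constant is zero, and both components of $X$ lie in $V^{S_0}$ and are locally trivial at $\Sigma$. Then $X\in\mathcal Z$. Therefore $r\geq c_1h-O(K_0+|\Sigma|)\geq\sqrt h$.

\subsubsection*{The group $\Sel\cap\cX_0$}
Now apply Lemmas~\ref{lModel} and~\ref{lMoment} with $\sqrt\epsilon$ in place of $\epsilon$, enlarging $S_0$ and $\cA$ accordingly. Let $S'$ be the set of primes of $S$ in $(B^\epsilon,B^{\sqrt\epsilon}]$. With negligible exceptions, each $L_i(\bt)$ has at least $\frac13\log(1/\epsilon)$ prime factors in $S'$. This gives the remaining conditions of Definition~\ref{dGood}.

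An element of $\cX_0$ has the form $z+x$. Here $z=x_0+\sum_ia_i\otimes L_i(\bt)$ with $x_0\in\cX_\Sigma$, and $x\in V^{S_0}$ vanishes on $S'$. There are $O_\Sigma(1)$ choices of $(x_0,a_1,\dots,a_k)$. For $q\in S$ dividing $L_j(\bt)$ we have
\begin{equation}\label{eRowAlg}
\rho_q(z)=[x_0/q]+\sum_{i\neq j}[L_i(\bt)/q](a_i+a_j)+[c/q]a_j+T_qa_j.
\end{equation}
For $q\in S_0$ this is fixed by the conditioning in Lemma~\ref{lModel}(iii). If $z+x\in\Sel$, then $\cA x=(\rho_q(z))_q$.

Detect this equation by a sum over $Y\in V^{S_0}$, and average as in Lemma~\ref{lMoment} with $e=1$. The additional sign does not depend on the random bits. So the expected number of solutions $x\neq0$ vanishing on $S'$ is at most
\[
4^{-m}\sum_H\#\{\mathbf u\in H^{S_0}:X\neq0,\ X|_{S'}=0\}+O(2^{-h})\ll2^{-|S'|}+2^{-h}.
\]
Indeed, $H=0\times V$ contributes nothing, and on every other $H$ the condition $X=0$ is proper. Thus, with negligible exceptions, every element of $\Sel\cap\cX_0$ has $x=0$.

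Finally, every type permitted by Lemma~\ref{lModel}(ii) occurs in $R_j$ with probability $1-o(1)$. Use the vanishing of \eqref{eRowAlg} at primes with $[L_i(\bt)/q]=[\Delta_{ij}/q]$ and with all possible characters. This gives \eqref{eAlg}. In particular $x_0$ is supported on $\Omega$, so $z$ is algebraic. If $Z_j=\F_2^{k-1}$, varying the vector also gives $a_i=a_j$ for all $i$. \qed

\section{Oscillation at the large primes}\label{sOsc}
Fix $\epsilon>0$ and a finite set $\cV$ of primitive, pairwise non-proportional linear forms on $\Z^n$ containing the coordinate forms. For each $\ell\in\cV$ let $\tau_\ell$ be a function on $\Z$. It may depend on $B$, but it takes a bounded number of values. Take $\bw$ uniformly in $|\bw|\leq X$, where $X/B$ is fixed. Write
\[
\ell(\bw)=\pm m_\ell\,p_{\ell,1}\cdots p_{\ell,K_\ell},
\]
where $m_\ell$ is a product of small primes and $p_{\ell,1}\leq\dots\leq p_{\ell,K_\ell}$ are large.

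The \emph{profile} of $\bw$ consists of the signs, the numbers $m_\ell$, $K_\ell$ and $\tau_\ell(\ell(\bw))$, and the symbols $[p_{\ell,i}/q]$ for all odd primes $q\mid\prod_{\ell'}m_{\ell'}$. It does not include the large primes themselves. Flips act on profiles as in \S\ref{ssSchur}. Namely, take $\ell\neq\ell'$, an index $i<K_\ell$, and a vector $\beta$ of sum zero indexed by the medium primes $q\mid m_{\ell'}$. Then add $\beta_q$ to $[p_{\ell,i}/q]$ and to $[p_{\ell,K_\ell}/q]$.

\begin{theorem}\label{tFlip}
The law of the profile differs from its average over the group generated by the flips by $O(\epsilon|\cV|)+o(1)$ in total variation. The implied constant depends only on $n$.
\end{theorem}

All other implied constants in this section may depend on all fixed data.

\subsection{Nilsequences}
We use the terminology of \cite{Leng}. The letter $\cL$ denotes a quantity $\exp(h^{O(1)})$, which may change from one occurrence to the next. A nilsequence $F(g(t)\Gamma)$ on $G/\Gamma$ is \emph{tame} if its degree is $O(1)$, its dimension is $h^{O(1)}$, and its complexity and Lipschitz norm are at most $\cL$. Let $G$ have step $s$, and let $G_{(s)}$ be the last non-trivial term of its lower central series. We quote four facts.

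\begin{enumerate}
\item[(N1)] If $f:[N]\to\mathbb C$ is $1$-bounded and one of its Gowers norms of fixed order is at least $(\log B)^{-O(1)}$, then $|\sum_{t\leq N}f(t)\psi(t)|\geq N/\cL$ for a $1$-bounded tame nilsequence $\psi$ \cite[Theorem 1.2]{LSS}.
\item[(N2)] Up to any prescribed uniform error $1/\cL$, a tame nilsequence is a sum of at most $\cL$ tame nilsequences on the same nilmanifold, each having a $G_{(s)}$-vertical frequency of size at most $\cL$ \cite[Lemma A.6]{Leng}.
\item[(N3)] Suppose that such a summand has frequency $\zeta\neq0$ and that its mean on $[N]$ has modulus at least $1/\cL$. Then either $N\leq\cL$, or there are at most $\dim G$ horizontal characters $\chi_i$ of size at most $\cL$ with $\|\chi_i\circ g\|_{C^\infty[N]}\leq\cL$, such that $\zeta$ vanishes on $G'_{(s)}$ for $G':=\bigcap_i\ker\chi_i$. This is the main theorem of \cite[\S1.2]{Leng}.
\item[(N4)] Given characters with these bounds, we have $g=\sigma g'\gamma$. Here $\sigma$ is $(\cL,N)$-smooth, $g'$ takes values in $G'$, and $\gamma$ is $\cL$-rational and periodic modulo $\Gamma$ with period at most $\cL$. Passing to $\cL$-rational subgroups and quotients, and translating by elements of size at most $\cL$, preserve tameness \cite[Appendices A and B]{Leng}.
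\end{enumerate}

The next lemma follows the Type I argument of Green--Tao \cite[\S3]{GTM}; compare \cite[\S5]{Leng} and \cite[Appendix A]{TW}. We include a proof because we need arbitrary residue classes.

\begin{lemma}\label{lTypeI}
Suppose that $A$ and $N/A$ exceed a fixed positive power of $B$. Let $f=\sum_ic_i1_{\cP_i}$, where $|c_i|\leq1$ and the $\cP_i\subseteq[N]$ are progressions. Assume that their differences lie in $[A/\cL,A\cL]$ and that each difference occurs at most $\cL$ times. If $|\sum_{t\leq N}f(t)\psi(t)|\geq N/\cL$ for a tame nilsequence $\psi$, then $|\sum_{t\in\cP}f(t)|\geq N/\cL$ for some progression $\cP\subseteq[N]$ of length at least $N/\cL$.
\end{lemma}

\begin{proof}
We induct on the step $s$. If $s=0$, then $\psi$ is constant. Since $\sum_t|f(t)|\leq\cL N$, we may assume by (N2) that $\psi$ has a vertical frequency $\zeta$. If $\zeta=0$, then $\psi$ descends to $G/G_{(s)}$ and induction applies. So let $\zeta\neq0$.

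For at least $A/\cL$ values of $a$, the sum of $\psi$ over a progression of difference $a$ has modulus at least $N/(A\cL)$. Apply (N3) to each. There are at most $\cL$ possible tuples of characters. So one tuple $(\chi_i)$ satisfies
\[
\|\chi_i\circ g(r_a+a\,\cdot\,)\|_{C^\infty[N/A]}\leq\cL
\]
for at least $A/\cL$ values of $a$, with certain integers $|r_a|\leq N$.

Write $\chi_i\circ g(t)=\sum_j\theta_jt^j$ and fix $j\geq1$. Suppose we know that $\|\theta_l\|_{\mathbb R/\Z}\leq\cL N^{-l}$ for all $l>j$. After multiplying $\chi_i$ by a bounded factorial, the coefficient of degree $j$ gives $\|\theta_ja^j\|_{\mathbb R/\Z}\leq\cL(A/N)^j$ for these $a$. By the Waring and Vinogradov lemmas of \cite[\S3]{GTM}, there is a positive integer $q\leq\cL$ with $\|q\theta_j\|_{\mathbb R/\Z}\leq\cL N^{-j}$. Replace $\chi_i$ by $q\chi_i$, which does not change $G'$. By descending induction on $j$ we reach $\|\chi_i\circ g\|_{C^\infty[N]}\leq\cL$ for every $i$.

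Now apply (N4). Split $[N]$ into at most $\cL$ progressions of length at least $N/\cL$. We do this so that on each one $\gamma\Gamma=\gamma_0\Gamma$ is constant and $\sigma$ may be replaced by a constant $\sigma_0$, losing at most half of the correlation in total. As $G'$ is normal, $F(\sigma_0g'(t)\gamma_0\Gamma)$ is a tame nilsequence on $G'/(G'\cap\Gamma)$. It is invariant under $G'_{(s)}$, so it descends to step at most $s-1$. On one of the progressions the correlation with $f$ is at least $N/\cL$. After an affine change of variable, the restriction of $f$ to it again satisfies our hypotheses. The inductive hypothesis finishes the proof.
\end{proof}

\subsection{Symbols of a proper divisor}
Fix the order of the Gowers norm. For a function $f$ on $[1,Y]$, write $\|f\|_Q$ for the average, over the classes modulo $Q$, of the Gowers norm of $f$ along that class.

\begin{lemma}\label{lGowers}
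Fix $A_0>0$. Let $B^{9/10}\leq Y\leq B^2$, and let $Q\leq B^{1/20}$ be a product of small primes. Let $f$ be $1$-bounded and supported on integers $u\leq Y$ composed of large primes. For each $u$ in the support let $a(u)$ be a divisor other than $1$ and $u$. Put
\[
f_q(u):=f(u)\Big(\frac{a(u)}q\Big).
\]
Then $\|f_q\|_{Qq}\leq(\log B)^{-A_0}$ for all but $\cL$ of the medium primes $q\nmid Q$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of exceptions. For $q\in\mathcal E$, apply (N1) on each class where the norm is at least $\frac12(\log B)^{-A_0}$. This gives a $1$-bounded function $\Psi_q$ with
\[
\mathrm{Re}\sum_uf_q(u)\Psi_q(u)\geq Y/\cL.
\]
It is a tame nilsequence along each class modulo $Qq$, and it vanishes on the classes not coprime to $Qq$.

Sum over $q\in\mathcal E$ and write $u=ab$ with $a=a(u)$. Split the sum according to which factor is smaller, and according to its dyadic range. Since $(a/q)=(u/q)(b/q)$, we can exchange the two factors by absorbing $(u/q)$ into $\Psi_q$. So we may assume that $A<a\leq2A$, where $B^\epsilon\ll A\leq Y^{1/2}$. Apply Cauchy--Schwarz and extend the sum to all pairs of positive integers. This gives
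\[
\sum_{A<a\leq2A}\ \sum_{b\leq Y/a}\Big|\sum_{q\in\mathcal E}\Big(\frac aq\Big)\Psi_q(ab)\Big|^2\geq\frac{Y|\mathcal E|^2}{\cL}.
\]
The diagonal contributes $O(Y|\mathcal E|)$. So either $|\mathcal E|\leq\cL$, or some pair $q\neq q'$ contributes at least $Y/\cL$. Assume the latter and put $Q'=Qqq'$.

Choose the class $ab\equiv r\bmod Q'$ with the largest contribution. It is coprime to $Q'$. Write $ab=r+Q't$ with $t\in[N]$ and $N\asymp Y/Q'$. In this variable $\Psi_q\overline{\Psi_{q'}}$ is a tame nilsequence. Its correlation with
\[
f^\ast(t):=\sum_{\substack{A<a\leq2A,\ (a,Q)=1\\ a\mid r+Q't}}\Big(\frac a{qq'}\Big)
\]
is at least $N/\cL$. By Lemma~\ref{lTypeI}, we have $|\sum_{t\in\cP}f^\ast(t)|\geq N/\cL$ for a progression $\cP$ with first term $t_0$ and difference $q_0\leq\cL$.

On the other hand, for $(a,Q')=1$ the number of $t\in\cP$ with $a\mid r+Q't$ is
\[
|\cP|\,\frac{(a,q_0)}{a}\,1_{(a,q_0)\mid r+Q't_0}+O(1).
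\]
Medium primes exceed $\cL$, so $(q_0,qq')=1$. Split $a$ into classes modulo $q_0$, and remove the condition $(a,Q)=1$ by M\"obius inversion. The character $(\cdot/qq')$ has partial sums at most $qq'$ along each resulting progression. By partial summation,
\[
\sum_{t\in\cP}f^\ast(t)\ll\frac{Nq_0^2\,2^{\omega(Q)}qq'}{A}+A\ll NB^{-\epsilon/2}+NB^{-1/4},
\]
because $q_0$, $2^{\omega(Q)}$ and $qq'$ are all $B^{o(1)}$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{tFlip}}
Put $\mathbf m=(m_\ell)_\ell$ and $m=\prod_\ell m_\ell$. By Markov's inequality for $\log m$, we have $m\leq B^{1/20}$ except with probability $O(\epsilon|\cV|)+o(1)$. Discarding a further proportion $o(1)$, we may assume that no $\ell(\bw)$ vanishes, that $(m_\ell,m_{\ell'})\leq\log B$ for $\ell\neq\ell'$, and that no medium prime divides $m$ twice. Fix the signs, the $K_\ell$ and the values of the $\tau_\ell$. There are $O(1)$ choices.

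For given $\mathbf m$ the symbols range over an $\F_2$-vector space, on which the flips act by translation. By Fourier expansion it suffices to prove that
\begin{equation}\label{eFourier}
\sum_{\mathbf m}\sum_\chi\big|\E[1_{\mathbf m}\chi]\big|=o(1).
\end{equation}
Here $1_{\mathbf m}$ is the indicator of all the fixed data, and $\chi$ runs over the characters that are non-trivial on some flip.

A character is specified by subsets $I_{\ell,q}\subseteq\{1,\dots,K_\ell\}$. If it is non-trivial on a flip, then there are a form $\ell$ and a medium prime $q\nmid m_\ell$ for which $I_{\ell,q}$ is proper and non-empty. Fix $\ell$, the form divisible by $q$, the tuple $\mathbf m'$ obtained by deleting $q$, and all the subsets. Let only $q$ vary, and put $m'=m/q$.

The function $1_{\mathbf m}\chi$, together with the cutoff $|\bw|\leq X$, is a product of $1$-bounded functions of the individual values $\ell'(\bw)$. The factor belonging to $\ell$, evaluated at $\pm m_\ell u$, has the form $f_q(u)$ of Lemma~\ref{lGowers}. Here $a(u)=\prod_{i\in I_{\ell,q}}p_{\ell,i}$ and $Y\asymp X/m_\ell$, and neither $f$ nor $a$ depends on $q$. Put $Q=m'/m_\ell$.

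Split $\bw$ into classes modulo $m$. On each class, the generalized von Neumann inequality for bounded functions (see \cite[Appendix C]{GTL}) bounds the average by a constant times a Gowers norm of $f_q$. This norm has order at most $|\cV|$ and is taken along the corresponding class modulo $Qq$.

Only classes with $m_{\ell'}\mid\ell'(\bw)$ for all $\ell'$ contribute. The kernel of $\ell$ modulo $m$ has $m^{n-1}$ elements. By the bound on the greatest common divisors, the conditions for $\ell'\neq\ell$ cut out a subgroup of it of index at least $Qq(\log B)^{-O(1)}$. So each class modulo $Qq$ arises at most $m^{n-1}(\log B)^{O(1)}/(Qq)$ times. Therefore
\[
\big|\E[1_{\mathbf m}\chi]\big|\ll\frac{(\log B)^{O(1)}}{m'q}\,\|f_q\|_{Qq}.
\]
By Lemma~\ref{lGowers}, the sum over medium $q$ is $O((\log B)^{-A_0}/m')$ for every $A_0$. There are $O(1)^{1+\omega(m')}$ choices of subsets, and $\sum_{\mathbf m'}O(1)^{\omega(m')}/m'\leq(\log B)^{O(1)}$. This proves \eqref{eFourier}. \qed

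\section{Constellations}\label{sConst}
In this section linear forms are considered up to scalars. Three distinct forms are \emph{rigid} if they span a space of dimension $\min(n,3)$. Any two of the $L_i$ belong to a rigid triple among the $L_i$.

\begin{definition}
A \emph{constellation} is a finite set $\cG$ of non-singular integer $n\times n$ matrices such that, for $g\neq g'$ in $\cG$, the sets $\{L_i\circ g\}_i$ and $\{L_i\circ g'\}_i$ have no rigid triple in common. Its \emph{edges} are the pairs $\{L_i\circ g,L_j\circ g\}$ with $g\in\cG$ and $i\neq j$. We write $e(\cG)$ for the number of distinct edges, and $\vol(\cG):=\max_g|g^{-1}|^n$.
\end{definition}

\subsection{Constellations with few edges}
\begin{theorem}\label{tConst}
There is $c_0>0$ such that the following holds for all large $y$. There are a finite set $\cQ$ of primes exceeding $\sqrt y$, a weight $\varpi>0$, and constellations $\cG_1,\dots,\cG_r$ with determinants composed of primes in $\cQ$, such that
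\begin{equation}\label{eConst}
|\cG_i|\leq e^{2y},\qquad\varpi\sum_i\vol(\cG_i)|\cG_i|\ll1,\qquad\varpi\sum_i\vol(\cG_i)e(\cG_i)\ll y^{-4}.
\end{equation}
Moreover, put $\pi(\bt):=0$ if $\bt$ is divisible by a prime in $\cQ$, and otherwise
\[
\pi(\bt):=\varpi\sum_i\#\{g\in\cG_i:\bt\in g\Z^n\}.
\]
Then $\pi\leq1$, and $\pi$ has mean at least $c_0$.
\end{theorem}

\begin{proof}
Let $T$ be a large constant. Call a sublattice of index $D$ \emph{round} if it has no non-zero vector shorter than $D^{1/n}/T$. For each round lattice fix one basis matrix $g$ with $|g|\ll_TD^{1/n}$. Then $|g^{-1}|^n\ll_T1/D$.

\subsubsection*{The case $n=2$}
Let $\cQ$ be the set of primes in $(\sqrt y,y]$. Let $\mathcal D$ be the set of their square-free products, and put $\varpi=1/|\mathcal D|$. For a lattice $\Lambda$ of index $D\in\mathcal D$ write $L_i(\Lambda)=c_i\Z$ with $c_i>0$. The $c_i$ are pairwise coprime divisors of $D$. Call $\Lambda$ \emph{rich} if $c_i\geq y^2$ for all $i$. We use the bases of the lattices that are both rich and round.

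If $\bt$ is divisible by no prime in $\cQ$, it lies in exactly one lattice of index $D$. For this lattice $c_i=(L_i(\bt),D)$. In particular $\pi\leq1$. Choose $\bt$ and $D$ at random. As $y\to\infty$, the numbers of prime factors of the $c_i$ tend to independent Poisson variables of mean $\frac12\log2$. With probability bounded away from zero they are all at least $4$, and then the lattice is rich.

A vector of content $f$ lies in $\sigma((f,D))$ lattices of index $D$, where $\sigma$ is the sum of divisors. So the number of these lattices that are not round is
\[
\ll\sum_{f\mid D}\sigma(f)\frac{D}{T^2f^2}\ll\frac D{T^2}.
\]
Their union has density $O(T^{-2})$. For a suitable fixed $T$, the mean of $\pi$ is therefore bounded below.

Group the matrices according to the dyadic range $D\asymp D_0$. Three forms in prescribed positions determine $g$ up to a scalar, and hence up to sign, since $\det g$ is square-free. So each matrix shares a triple with $O(1)$ others, and each group splits into $O(1)$ constellations. There are $\sigma(D)\ll D$ lattices of index $D$, and $\sum_D\sigma(D)\leq e^{2y}$. This gives the first two bounds in \eqref{eConst}.

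To count edges, fix $i\neq j$ and dyadic ranges $c_i\asymp C_i$ and $c_j\asymp C_j$. The primitive forms $\ell=c_i^{-1}L_i\circ g$ and $\ell'=c_j^{-1}L_j\circ g$ satisfy
\[
|\ell|\ll\frac{\sqrt{D_0}}{C_i},\qquad|\ell'|\ll\frac{\sqrt{D_0}}{C_j},\qquad\det(\ell,\ell')=\pm\Delta_{ij}D',\qquad D':=\frac D{c_ic_j}\in\mathcal D.
\]
For $H_1\leq H_2$, the number of pairs of primitive vectors of sizes at most $H_1$ and $H_2$ with a given determinant is
\[
\ll\sum_{0<|\ell|\leq H_1}\Big(1+\frac{H_2}{|\ell|}\Big)\ll H_1H_2.
\]
So the number of these edges, divided by $D_0$, is
\[
\ll\frac1{C_iC_j}\,\#\Big\{D'\in\mathcal D:D'\asymp\frac{D_0}{C_iC_j}\Big\}.
\]
Summing over $D_0$ gives $O(|\mathcal D|/(C_iC_j))$. Summing over dyadic $C_i,C_j\gg y^2$ gives the third bound.

\subsubsection*{The case $n\geq3$}
Put $H=y^2$ and let $\cQ$ be the set of primes in $(H^n,2H^n]$. We use all round lattices of index $p\in\cQ$. A vector not divisible by $p$ lies in $(p^{n-1}-1)/(p-1)$ lattices of index $p$. Let $\varpi^{-1}$ be the sum of these numbers over $\cQ$, so that $\varpi\asymp H^{n-n^2}\log H$ and $\pi\leq1$. Counting short vectors shows that a proportion $O(T^{-n})$ of the lattices are not round. So $\pi$ has mean at least $1/2$ for a suitable $T$. There are $O(H^{n^2}/\log H)$ matrices, which gives the first two bounds.

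Each $L_i\circ g$ is primitive, since its content divides $p$ and its size is $O(H)$. Sharing a given rigid triple in given positions thus imposes $3n$ independent linear conditions on $g'$, up to signs. Hence each matrix shares a rigid triple with $O(H^{n^2-3n})$ others. Greedy colouring gives $O(H^{n^2-3n})$ constellations, each with $O(H^{2n})$ edges. The last sum in \eqref{eConst} is then $O(H^{-n}\log H)$.
\end{proof}

\subsection{Averaging over a constellation}\label{ssAverage}
In the class group case, from now on the dimension of a radical or of a quotient of $\Sel$ means the pair of dimensions of its two parts. Fix $j\geq0$ and $u\geq-j$. In the two cases we use the respective test functions
\[
\phi(s):=1_{s=j}-\alpha_j1_{s\equiv j\bmod2},\qquad\phi(s_1,s_2):=1_{s_2-s_1=u}\,(1_{s_1=j}-\gamma_{j,u}).
\]
The classical formulas for the ranks of random alternating and rectangular matrices over $\F_2$ (see \cite{Gerth,PR}) give the following. For every $\kappa>0$ there is $K_1$ such that, for $C$ uniform in $\Alt(\cY)$,
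\begin{equation}\label{eRandom}
|\E\,\phi(\dim\mathrm{rad}\,C)|\leq\kappa\qquad\text{whenever }|\cY|\geq2^{K_1}.
\end{equation}
For good $\bt$ let $\nu(\bt)$ be the dimension of the space \eqref{eSchur}.

\begin{theorem}\label{tAverage}
Fix $\Sigma$, $K_0$ and $0<\epsilon<1/10$, and let $\kappa,K_1$ satisfy \eqref{eRandom}. Let $\cG$ be a constellation and let $\theta:\Z^n\to[0,1]$ be periodic. Then
\[
\limsup_{B\to\infty}\frac1{B^n}\Big|\sum_{g\in\cG}\sum_{\substack{\bt\in g\Z^n\text{ good}\\|\bt|\leq B}}\theta(\bt)\phi(\nu(\bt))\Big|\ll\vol(\cG)\Big(\sqrt{|\cG|\,e(\cG)}\,\log\frac1\epsilon+\epsilon|\cG|^2+\kappa|\cG|\Big).
\]
The implied constant depends only on $n$ and $k$.
\end{theorem}

\begin{proof}
Put $X=nB\max_g|g^{-1}|$. The double sum equals $\sum_{|\bw|\leq X}\Phi(\bw)$, where $\Phi(\bw)$ is the sum of $\theta(g\bw)\phi(\nu(g\bw))$ over those $g$ for which $g\bw$ is good and $|g\bw|\leq B$.

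Let $\cV$ consist of the coordinate forms, the forms $L_i\circ g$ and the rows of the matrices $g$, all made primitive. Then $|\cV|\ll|\cG|$. Choose the $\tau_\ell$ so that the profile determines each $\theta(g\bw)$ and each condition $|g\bw|\leq B$. Let them also record the classes of the large primes modulo $8$, modulo the primes in $\Sigma$, and modulo the contents of the $L_i\circ g$. Discard the proportion $o(1)$ of $\bw$ for which some medium or large prime divides $\prod_\ell\ell(\bw)$ twice.

Let $\boldsymbol\sigma(\bw)$ list the symbols between two large primes dividing $\ell(\bw)\ell'(\bw)$, for all edges $\{\ell,\ell'\}$. By \eqref{eRow}, \eqref{eForm} and quadratic reciprocity, the profile $\mathbf p$ and the list $\boldsymbol\sigma$ determine the form $M_g$ attached to each $g\bw$.

Fix an orbit $\mathcal O$ of profiles under the flips. Let $\mathcal S$ be the set of lists that occur together with some profile in $\mathcal O$. Then
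\begin{equation}\label{eEntropy}
\log_2|\mathcal S|\leq\sum_{\text{edges }\{\ell,\ell'\}}(K_\ell+K_{\ell'})^2,
\end{equation}
which is bounded independently of $B$. The same formulas define $M_g$ for every pair $(\mathbf p,\boldsymbol\sigma)\in\mathcal O\times\mathcal S$, whether or not that pair occurs. Through the right side of \eqref{eSchur} they define $\Phi(\mathbf p,\boldsymbol\sigma)$. Theorem~\ref{tFlip} gives
\begin{equation}\label{eMax}
\E_\bw|\Phi(\bw)|\leq\E_{\mathcal O}\,\E_{\mathbf p\in\mathcal O}\max_{\boldsymbol\sigma\in\mathcal S}|\Phi(\mathbf p,\boldsymbol\sigma)|+O(\epsilon|\cG|^2)+o(1).
\end{equation}

Now fix $\boldsymbol\sigma$ and take $\mathbf p$ uniformly in $\mathcal O$. Thus $\mathbf p$ arises from a base profile by independent uniform flips $\beta_{p,\ell'}$. There is one for each large prime $p\neq p^+$ and each form $\ell'$ other than that of $p$. The set of $g$ that contribute to $\Phi$, their weights, and their data $A_g$, $N_g$, $A_g^\ast$ do not vary. By \eqref{eFlip}, the entries of $C_g$ are polynomials of degree at most two in the flips. The spaces $\cY_g$ are determined by a bounded number of affine functions of the flips.

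We claim that, up to $o(1)$ in total variation, the $C_g$ are uniform, mutually independent, and independent of these affine functions. Since all dimensions are bounded, it suffices to show that every non-zero linear functional of $(C_g)_g$ has a polar form of rank at least $\sqrt h$.

Choose a matrix $g$ and large primes $p,p'$ such that the functional involves the $(p,p')$ block of $C_g$. Say $p\mid L_a(g\bw)$ and $p'\mid L_{a'}(g\bw)$. If $a\neq a'$, choose $i$ with $L_a,L_{a'},L_i$ rigid and put $i'=a$. If $a=a'$, choose $i,i'$ with $L_a,L_i,L_{i'}$ rigid. Restrict the polar form to the pair of variables
\[
(\beta_{p,\,L_i\circ g},\ \beta_{p',\,L_{i'}\circ g}).
\]
A form $C_{g'}$ can involve both variables only if $g'$ shares this rigid triple with $g$, which forces $g'=g$. So the restriction is $A^\ast_{g,\xi}$ on $\mathbb B_i\times\mathbb B_{i'}$. Here $\xi$ is the tensor of coefficients of the block if $p\neq p'$, and $\xi=e_1\otimes e_2+e_2\otimes e_1$ if $p=p'$. In either case $\xi$ is admissible. The claim follows from Definition~\ref{dGood}.

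Condition on the affine functions. We have $\dim\cY_g\geq K_1$, so \eqref{eRandom} and Hoeffding's inequality give
\[
\mathbb P_{\mathbf p}\big(|\Phi(\mathbf p,\boldsymbol\sigma)|>\kappa|\cG|+z\big)\leq2\exp\big(-z^2/(2|\cG|)\big)+o(1)\qquad(z>0),
\]
uniformly in $\mathcal O$ and $\boldsymbol\sigma$. A union bound over $\mathcal S$ yields
\[
\E_{\mathbf p\in\mathcal O}\max_{\boldsymbol\sigma\in\mathcal S}|\Phi(\mathbf p,\boldsymbol\sigma)|\ll\kappa|\cG|+\sqrt{|\cG|\log(2|\mathcal S|)}+o(1).
\]
At most two prime factors of $\ell(\bw)$ exceed $\sqrt X$. By Mertens' theorem $\E K_\ell^2\ll(\log(1/\epsilon))^2$ for large $B$. Inserting this and \eqref{eEntropy} into \eqref{eMax}, and using Cauchy--Schwarz, completes the proof.
\end{proof}

\section{Proof of main theorems}\label{sFinal}
Both problems are covered by the following statement, in which $P$ need not be generic.

\begin{theorem}\label{tMain}
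In either case of \S\ref{ssStructures}, and for each test function $\phi$ of \S\ref{ssAverage}, we have
\[
\sum_{\bt\in\cB(B)}\phi(\dim\Sel/\Alg)=o(B^n).
\]
\end{theorem}

\begin{proof}
Let $J$ be a large integer and put $\kappa=J^{-2}$. Choose $\Sigma$ and $K_0$ by Theorem~\ref{tGood}, and $K_1$ by \eqref{eRandom}. Take large numbers $y_1,\dots,y_J$ such that the sets $\cQ$ of Theorem~\ref{tConst} are disjoint from each other and from $\Sigma$. Let $\pi_1,\dots,\pi_J$ be the resulting functions. We have
\[
1=\sum_{i\leq J}\pi_i\prod_{l<i}(1-\pi_l)+\prod_{l\leq J}(1-\pi_l).
\]
The periods are coprime, so the last product has mean at most $(1-c_0)^J$.

Consider the $i$-th summand. Let $\theta$ be the product of $\prod_{l<i}(1-\pi_l)$ with the indicator of our residue class. Put $y=y_i$ and $\epsilon=e^{-3y}$. By Theorem~\ref{tGood}, at a cost $O(\kappa B^n)$ we may restrict to good points and replace $\dim\Sel/\Alg$ by $\nu$. A good point is divisible by no prime in $\cQ$, because $P(\bt)$ is $\Sigma$-square-free. So we may expand $\pi_i$ as a sum over constellations and apply Theorem~\ref{tAverage} to each. By \eqref{eConst} and Cauchy--Schwarz, the summand contributes
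\[
\ll B^n\big(y^{-2}\log(1/\epsilon)+\epsilon e^{2y}+\kappa\big)\ll B^n(y^{-1}+\kappa).
\]
If every $y_i$ is at least $J^2$, the total is $O(B^n((1-c_0)^J+J^{-1}))$ for large $B$. Now let $J\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{tSelmer}}
The first assertion is the elliptic case of Theorem~\ref{tMain}. Every moment of $|\Sel^2(E(\bt))|$ is bounded, by \cite[\S5.2]{KPS}; see also \cite{KS}. Hence $2^{ms(\bt)}$ is uniformly integrable. For either parity of $j$ we have $\sum_j\alpha_j2^{mj}=\prod_{i=1}^m(1+2^i)$, see \cite{HB,PR}. The second assertion follows. \qed

\subsection{Proof of Corollary \ref{cRank}}\label{ssCor}
We first show that $a_1=\dots=a_k$ in Theorem~\ref{tGood}. For generic $P$ with $n\geq3$ this is part of that theorem.

Let $P$ be generic with $n=2$, and take valuations in \eqref{eAlg} at the prime attached to $\Delta_{i,i+1}$. For $j=i$ the right side has valuation $a_i+a_{i+1}$. For $j\notin\{i,i+1\}$ it has valuation $0$. So $a_i=a_{i+1}$.

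Under the other hypothesis, add the equations \eqref{eAlg} for two indices $j$ and $l$. Then $\delta(a_j+a_l)$ has even valuation at every prime not dividing $c\prod\Delta_{ij}$. But the Kummer image of $(r_a,0)$ has both differences $r_a-r_b$ among its components. So $a_j=a_l$.

It follows that, for almost all $\bt$,
\begin{equation}\label{eMinimal}
\Alg=\Sel\cap\{a\otimes P(\bt)+\delta(a):a\in V\}.
\end{equation}
In the elliptic case this is the image of the $2$-torsion. So $s(\bt)=\dim\Sel^2(E(\bt))-2$ for almost all $\bt$. This number bounds the rank, and $(-1)^{s(\bt)}$ is the root number \cite{Monsky}. The numerical claims follow from Theorem~\ref{tSelmer} and uniform integrability, since $\sum_jj\alpha_j<1.33$ for either parity.

The root number of a twist of $E$ by $d$ depends only on the square classes of $d$ at the places dividing $\Omega\infty$, and both signs occur as $d$ varies. Since $P$ has a simple linear factor, it represents every square class over every $\Q_v$. By weak approximation, both signs occur for a positive proportion of $\bt$. \qed

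\subsection{Proof of Theorem \ref{tClass}}
The proof of \eqref{eMinimal} for generic $P$ applies equally in the class group case. Put $d=P(\bt)$. The class $e_1\otimes d$ always lies in $\Sel$. The class $e_2\otimes(-d)$ satisfies every finite local condition, and it satisfies the one at infinity exactly when $d<0$. Let $r$ be the narrow $4$-rank. By \eqref{eRedei}, for almost all $\bt$ the dimension of $\Sel/\Alg$ is $(r,r)$ if $d<0$ and $(r,r+1)$ if $d>0$. Apply Theorem~\ref{tMain} with $u=0$ and with $u=1$. \qed

\end{document}
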